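\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbf{Z}} \def\Q{\mathbf{Q}} \def\F{\mathbf{F}} \def\A{\mathbf{A}}
\def\T{\mathbf{T}} \def\OL{\mathcal{O}}
\def\m{\mathfrak{m}} \def\n{\mathfrak{n}} \def\p{\mathfrak{p}}
\def\q{\mathfrak{q}} \def\PP{\mathfrak{P}} \def\XX{\mathfrak{X}}
\def\wt{\widetilde} \def\ol{\overline}
\def\SL{\mathrm{SL}} \def\GL{\mathrm{GL}} \def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}} \def\Tor{\mathrm{Tor}} \def\ord{\mathrm{ord}}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{A Bernstein inequality for Hida families}
\author{Claude}
\date{Autonomous unpublished manuscript}

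\begin{abstract}
The method of Calegari and Geraghty depends on knowing that the cohomology
of a tower of arithmetic manifolds has codimension at most $l_0$. For torsion
classes, they deduce this from a conjectural vanishing theorem. We give a
different source for the inequality, which uses neither vanishing nor Galois
representations. Let $m>1$ be a power of $p$, and let $F$ be any totally
imaginary field containing the $m$-th roots of unity. For a simply connected
group over $F$ which is split at $p$, and outside a few bad primes, we show
that a mod $p$ Hida family of codimension $l_0+s$ has multiplicity divisible
by $m^s$. For odd $p$, we also prove that families of multiplicity prime to
$p$, and reduced families lying in a single degree, are coisotropic for the
Hilbert symbol. This is a reciprocity law for their Hecke eigenvalues. The
proofs regard the cohomology of the metaplectic cover as a quantization of
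mod $p$ cohomology.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns lower bounds for the dimension of $p$-adic families
through torsion classes in the cohomology of arithmetic groups.
Hida~\cite{Hi98} conjectured that ordinary cuspidal cohomology has codimension
$l_0=\mathrm{rank}(G_\infty)-\mathrm{rank}(K_\infty)$ in weight space. The
bound $\mathrm{codim}\ge l_0$ is a non-abelian form of Leopoldt's conjecture.
The opposite bound
\begin{equation}\label{eq:main}
\mathrm{codim}\le l_0
\end{equation}
says that there are as many eigenclasses as the Euler characteristic formula
predicts Galois representations. Its analogue for Taylor--Wiles towers is the
main step in the modularity lifting theorems of Calegari and
Geraghty~\cite{CG}.

The usual way to prove~\eqref{eq:main} is to bound the number of degrees in
which cohomology occurs, and then to apply \cite[Lemma~6.2]{CG}. This works in
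characteristic zero at a classical tempered cusp form; see Newton's appendix
to~\cite{Han}, and also~\cite{KT}. For a torsion class, the required bound is
part of Conjecture~B of~\cite{CG}. Most progress towards that conjecture, such
as~\cite{Sch,ACC}, comes from the boundary of Shimura varieties, and so
concerns $\GL(n)$ over totally real and CM fields.

Here we obtain~\eqref{eq:main} from another principle. Suppose that the base
field is totally imaginary. Then $l_0$ is exactly half the dimension of weight
space, and~\eqref{eq:main} has the shape of Bernstein's inequality for modules
over the Weyl algebra. We show that, when the field contains $\mu_p$, there
really is a non-commutative algebra behind it. In characteristic $p$,
Bernstein's inequality only holds for multiplicities prime to $p$, and our
theorems have restrictions of the same kind.

\medskip

Let $m>1$ be a power of a prime $p$, and let $F$ be a totally imaginary field
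of degree $d$ containing $\mu_m$. Let $G$ be an absolutely almost simple,
simply connected group over $F$ of rank $r$, so that $l_0=rd/2$. Let $X_*$ be
its coroot lattice. Let $B$ be the Weyl-invariant symmetric bilinear form on
$X_*$ such that $B(\alpha^\vee,\alpha^\vee)=2$ for short coroots. We assume
throughout that:
\begin{enumerate}
\item $G$ is split over $F_v$ for every $v|p$.
\item $p$ does not divide the discriminant of $B$.
\end{enumerate}
For forms of $\SL(n)$, the second condition says that $p\nmid n$. In
particular, taking $m=2$, we may take $G=\SL(n)$ for any odd $n$ over
\emph{any} totally imaginary field.

Let $T_p$ be the group of points of a split maximal torus of
$G(F\otimes\Q_p)$. Write its maximal compact subgroup $T_0$ as the product of
its torsion subgroup and a group $\Gamma\simeq\Z_p^{rd}$. Let $k$ be a finite
field of characteristic $p$, and let $W=W(k)$. Let $(Y_n)$ be the Hida tower of
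arithmetic manifolds of some sufficiently small tame level, and let $\m$ be
any ordinary maximal ideal of the Hecke algebra
(see~\S\ref{sec:homology} for the definitions). Put
$$M_i=\varprojlim_n H_i(Y_n,W)^{\ord}_{\m},\qquad
\ol M_i=\varprojlim_n H_i(Y_n,k)^{\ord}_{\m}.$$
The $\ol M_i$ are finitely generated over $\Lambda=k[[\Gamma]]$, which has
dimension $2l_0$. If $\p$ is a minimal prime of the support of
$\bigoplus\ol M_i$, its \emph{multiplicity} is
$$e(\p)=\sum_i(-1)^i\length_{\Lambda_\p}(\ol M_i)_\p .$$

\begin{theorem}\label{thm:div}
Let $\p$ be a minimal prime of the support of $\bigoplus\ol M_i$, of height
$l_0+s$ with $s>0$. Then $m^s$ divides $e(\p)$. In particular, every component
of multiplicity prime to $p$ satisfies~\eqref{eq:main}.
\end{theorem}

Nothing is assumed about $\m$. It need not lift to characteristic zero, and no
Galois representation need be attached to it.

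\medskip

Our second result takes the operators $U_p$ into account. Fix a generator
$\zeta$ of $\mu_m$. The form $B$ and the Hilbert symbols at the places above
$p$ define an alternating pairing
$\langle\ ,\ \rangle:T_p\times T_p\to\Z/m\Z$ by
\begin{equation}\label{eq:pairing}
\zeta^{\langle\lambda(x),\mu(y)\rangle}
=\prod_{v|p}(x_v,y_v)_v^{B(\lambda,\mu)},
\qquad \lambda,\mu\in X_* .
\end{equation}
Let $\Delta$ be the $p$-power torsion subgroup of $T_p$, and suppose that $p$
is odd. Then $\Delta$ is isotropic, and we put $\Pi=\Delta^\perp/\Delta$. This
has finite index in $T_p/\Delta$, and it acts on $M_i$ and $\ol M_i$. Let
$\Pi_0$ be its maximal compact subgroup, and let
$$R=k[[\Pi_0]]\otimes_{k[\Pi_0]}k[\Pi].$$
Define $R_W$ in the same way over $W$. We regard primes of $R$ as primes of
$R_W$. The ring $R$ has a Poisson bracket, determined by
$\{s,t\}=\langle s,t\rangle\, st$ for $s,t\in\Pi$.

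\begin{theorem}\label{thm:coiso}
Let $p$ be odd, and let $\PP$ be a prime of $R$. Suppose that one of the
following holds.
\begin{enumerate}
\item[(a)] $\PP$ is minimal in the support of $\bigoplus\ol M_i$, and
$\sum(-1)^i\length_{R_\PP}(\ol M_i)_\PP$ is prime to $p$.
\item[(b)] For some $a$, the module $(M_i)_\PP$ is non-zero for $i=a$, and is
zero for $i<a$ and for $i=a+1$. Moreover, the image of $(R_W)_\PP$ in
$\End((M_a)_\PP)$ has maximal ideal generated by $p$.
\end{enumerate}
Then $\{\PP,\PP\}\subset\PP$, and $\dim R/\PP\ge l_0$.
\end{theorem}

The last hypothesis in (b) says that $\PP$ is a reduced generic point of the
special fibre of the algebra generated by $R_W$ in $\End(M_a)$. Case (b)
allows $M_a$ to be $p$-power torsion, and makes no assumption on its
multiplicity.

Let $V$ be the quotient of $\Pi\otimes\F_p$ by the radical of the pairing. It
is a symplectic space of dimension $2l_0$.

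\begin{corr}[Reciprocity]\label{cor:recip}
In the situation of Theorem~\ref{thm:coiso}, suppose that $\dim R/\PP=l_0$,
and let $\kappa$ be the fraction field of $R/\PP$. For every derivation $\xi$
of $\kappa$, the homomorphism $t\mapsto\xi(t)/t$ from $\Pi$ to $\kappa$
factors through $V$. These homomorphisms form a Lagrangian subspace of
$\Hom(V,\kappa)$.
\end{corr}

If the family carried an ordinary Galois representation, each $\xi$ would give
a class in adjoint Galois cohomology. One would then expect the isotropy in
Corollary~\ref{cor:recip} to express that the local invariants of a global cup
product add up to zero. The corollary holds for groups and fields where no
such representation is known to exist.

\medskip

These results fall short of what one would like. We do not prove any part of
Conjecture~B, we obtain no new modularity theorem, and we do not
prove~\eqref{eq:main} for every component. Theorem~\ref{thm:div} says nothing
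when $e(\p)=0$, and neither theorem excludes a small component which is
sufficiently non-reduced (Remark~\ref{rem:sharp}).

\medskip

The idea of the proof is as follows. The $m$-fold metaplectic cover of $G$
defines a rank one local system on each $Y_n$ with coefficients in $W[\zeta]$.
It is trivial modulo $\zeta-1$. Hence ordinary mod $p$ homology has two lifts
to characteristic zero, the usual one and the metaplectic one. On the second,
the diamond and $U_p$ operators commute only up to the
symbol~\eqref{eq:pairing}. The essential arithmetic input is the product
formula for Hilbert symbols, which splits the cover over $G(F)$.

The covers are due to Moore, Matsumoto, Deligne and Brylinski--Deligne; we
use~\cite{BD}. The closest earlier work known to us is that of Hill and
Loeffler~\cite{HL}, who interpolate metaplectic cohomology $p$-adically and
study the action of the non-commutative torus on it.
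Lemma~\ref{lem:gabber} is the trace argument in Gabber's theorem on
characteristic varieties~\cite{Gab}, in the form attributed to Knop
in~\cite{Gin}. Lemma~\ref{lem:div} is modelled on the use of the Azumaya
property for differential operators in characteristic $p$, as in~\cite{Bit}.

Section~\ref{sec:algebra} contains the algebra. In Section~\ref{sec:homology}
we construct the two lifts as complexes with Hecke action. The theorems are
proved in Section~\ref{sec:proofs}.

\section*{Notation}

Let $\OL=W[\zeta]$, where we identify $\zeta\in F$ with a primitive $m$-th root
of unity in $\ol\Q_p$. This is a discrete valuation ring with uniformizer
$\varpi=\zeta-1$ and residue field $k$. Its fraction field is $E$. We write
$\A^\infty$ for the finite adeles of $F$, we put
$\OL_{F,p}=\OL_F\otimes\Z_p$, and we let $g$ be the number of places of $F$
above $p$. For an abelian group $H$, the subgroup of $m$-th powers is $H^m$.
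The symbol $(\ ,\ )_v$ is the Hilbert symbol of order $m$.

\section{Some Non-Commutative Algebra}\label{sec:algebra}

A module over a quantum torus at a root of unity can have small support. The
results of this section show that its reduction must then be large in some
other sense.

\subsection{Divisibility}

\begin{lemma}\label{lem:div}
Let $S$ be a commutative Noetherian local $\OL$-algebra whose maximal ideal
contains $\varpi$. Let $H$ be a finitely generated $S$-module such that
$H/\varpi$ has finite length. Suppose that $H$ has $S$-linear automorphisms
$x_1,\dots,x_h,y_1,\dots,y_h$ such that
$$x_ix_j=x_jx_i,\qquad x_iy_j=\zeta^{\delta_{ij}}y_jx_i .$$
Then $\length(H/\varpi)-\length(H[\varpi])$ is divisible by $m^h$.
\end{lemma}

\begin{proof}
The module $H$ has dimension at most one. By \cite[Lemma~A.2.7]{Ful},
$$\length(H/\varpi)-\length(H[\varpi])
=\sum_{\q}\length_{S_\q}(H_\q)\cdot\length(S/(\q,\varpi)),$$
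where $\q$ runs over the minimal primes of the support of $H$ which do not
contain $\varpi$. It therefore suffices to show that each
$\q^jH_\q/\q^{j+1}H_\q$ has dimension divisible by $m^h$ over the residue
field of $\q$. This field has characteristic zero, so $\zeta$ has order $m$ in
it. Extend scalars to an algebraic closure, and decompose into simultaneous
generalized eigenspaces for the $x_i$. The eigenvalues are non-zero. The
automorphism $y_j$ multiplies the $j$-th eigenvalue by $\zeta$ and fixes the
others. So the eigenspaces fall into sets of $m^h$, and the spaces in each set
have the same dimension.
\end{proof}

\subsection{Involutivity}

\begin{df}
Let $A$ be a regular local $k$-algebra with maximal ideal $\n$ and residue
field $\kappa$. A \emph{quantization} of $A$ is an $\OL$-flat algebra $\wt A$
with $\wt A/\varpi=A$, which is finite over a central Noetherian local
$\OL$-subalgebra whose maximal ideal contains $\varpi$.
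\end{df}

Such an $\wt A$ is a Noetherian local ring, and we write $\wt\n$ for the
preimage of $\n$. We define a bracket on $A$ by
$[\wt f,\wt f']\equiv\varpi\{f,f'\}\bmod\varpi^2$, where $\wt f,\wt f'$ are
any lifts of $f,f'$.

\begin{lemma}\label{lem:gabber}
Let $H$ be a $\varpi$-torsion free $\wt A$-module such that $N=H/\varpi$ has
finite length $\ell$. Then $\ell\cdot\{f,f'\}\in\n$ for all $f,f'\in\n$.
\end{lemma}

\begin{proof}
We include the argument, since it is usually given in characteristic zero.
Choose $s\ge1$ with $\n^sN=0$. Then $\wt\n^{2s}H\subset\varpi^2H$. Choose a
coefficient field $\kappa\subset A/\n^{2s}$, and call an element of $\wt A$
\emph{constant} if its image in $A/\n^{2s}$ lies in $\kappa$. Choose a
$\kappa$-basis $e_1,\dots,e_\ell$ of $N$ such that the spans
$N_j=\langle e_1,\dots,e_j\rangle$ satisfy $\n N_j\subset N_{j-1}$. Lift it to
a column $\wt e$ of elements of $H$. Modulo $\varpi^2H$, we may write
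$$\wt f\,\wt e\equiv(a+\varpi a')\wt e,\qquad
\wt f'\,\wt e\equiv(b+\varpi b')\wt e,$$
where $a,a',b,b'$ are matrices with constant entries, and $a,b$ are strictly
lower triangular. Then
$$\wt f\wt f'\,\wt e_i\equiv\bigl((b+\varpi b')(a+\varpi a')\wt e\bigr)_i
+\sum_{j<i}[\wt f,b_{ij}]\,\wt e_j,$$
and there is a similar formula for $\wt f'\wt f\,\wt e_i$. Identify
$\varpi H/\varpi^2H$ with $N$. The last sum then lies in $N_{i-1}$.

The matrix $ba-ab$ is strictly lower triangular with constant entries. These
have image zero in $\kappa$, because $f$ and $f'$ commute on $N$. They
therefore lie in $\varpi\wt A+\wt\n^{2s}$, so $((ba-ab)\wt e)_i$ also defines
an element of $N_{i-1}$. Subtracting the two formulas gives
$$\{f,f'\}\,e_i\equiv\bigl((b'a-ab'+ba'-a'b)e\bigr)_i \mod N_{i-1}.$$
Hence $\{f,f'\}$ has trace zero on the $\kappa$-vector space $N$. This trace is
$\ell$ times the image of $\{f,f'\}$ in $\kappa$.
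\end{proof}

\begin{prop}\label{prop:coiso}
Let $\wt A$ be a quantization of $A$. Let $\wt C$ be a chain complex of
$\varpi$-torsion free $\wt A$-modules in non-negative degrees, with finitely
generated total homology. Put $\ol C=\wt C/\varpi$. Suppose that one of the
following holds.
\begin{enumerate}
\item[(a)] The $H_i(\ol C)$ have finite length, and
$\sum(-1)^i\length H_i(\ol C)$ is prime to $p$.
\item[(b)] There is a flat commutative Noetherian local $W$-algebra $A_W$ with
$A_W/p=A$, and a complex $C$ of $p$-torsion free $A_W$-modules in non-negative
degrees, with finitely generated homology, such that $C/p=\ol C$. For some
$a$, the module $M=H_a(C)$ is non-zero, and $H_i(C)=0$ for $i<a$ and for
$i=a+1$. The image of $A_W$ in $\End(M)$ has maximal ideal generated by $p$.
\end{enumerate}
Then $\{\n,\n\}\subset\n$.
\end{prop}

\begin{proof}
Write $\wt H_i=H_i(\wt C)$. There are exact sequences
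\begin{equation}\label{eq:ses}
0\to\wt H_i/\varpi\to H_i(\ol C)\to\wt H_{i-1}[\varpi]\to0 .
\end{equation}

Assume (a). The $\varpi$-power torsion submodule of $\wt H_i$ embeds in
$\wt H_i/\varpi^j$ for large $j$, so it has finite length. The kernel and
cokernel of $\varpi$ on it therefore have the same length. Let $\wt H_i'$ be
the quotient of $\wt H_i$ by this submodule. By~\eqref{eq:ses},
$$\sum(-1)^i\length H_i(\ol C)=\sum(-1)^i\length(\wt H_i'/\varpi).$$
Some term on the right is prime to $p$, and Lemma~\ref{lem:gabber} applies.

Assume (b). We compute
$\beta=\dim_\kappa H_{a+1}(\kappa\otimes^{\mathbf L}_A\ol C)$ using each of
the two lifts. Let $c=\dim A$, and lift a regular system of parameters of $A$
to $f_1,\dots,f_c\in A_W$. By hypothesis, we may change the $f_i$ by multiples
of $p$ so that they annihilate $M$. Then $M$ is a module over the discrete
valuation ring $A_W/(f_1,\dots,f_c)$, which has uniformizer $p$. So $M$ is a
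sum of $\ell>0$ cyclic modules, of which $\ell'\le\ell$ are torsion. The
vanishing of $H_{a-1}(C)$ and $H_{a+1}(C)$ gives
$$H_a(\ol C)=\kappa^{\ell},\qquad H_{a+1}(\ol C)=M[p]=\kappa^{\ell'}.$$
Each cyclic summand has a Koszul resolution, on $c$ elements if it is torsion
free and on $c+1$ elements otherwise. Hence
\begin{equation}\label{eq:beta}
\beta=\dim_\kappa\Tor_1^{A_W}(\kappa,M)=c\ell+\ell'.
\end{equation}

Now suppose that $\{f,f'\}$ is a unit for some $f,f'\in\n$. Then
$\varpi\in\wt\n^2$. By~\eqref{eq:ses} and Nakayama's lemma, $\wt H_i=0$ for
$i<a$, and $\wt H_a/\varpi=\kappa^\ell$. Thus
$\wt\n\wt H_a=\varpi\wt H_a$, and so
$$\varpi\wt H_a\subset\wt\n^2\wt H_a=\varpi^2\wt H_a .$$
It follows that $\varpi\wt H_a=0$ and $\wt H_a=\kappa^\ell$. The
sequence~\eqref{eq:ses} for $i=a+1$ becomes
$$0\to\wt H_{a+1}/\varpi\to\kappa^{\ell'}\to\kappa^{\ell}\to0 .$$
Hence $\ell'=\ell$ and $\wt H_{a+1}=0$. Since $\varpi\in\wt\n^2$, we have
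$\Tor_1^{\wt A}(\kappa,\kappa)=\wt\n/\wt\n^2=\n/\n^2$, and so
$$\beta=\dim_\kappa\Tor_1^{\wt A}(\kappa,\kappa^\ell)=c\ell .$$
This contradicts~\eqref{eq:beta}, because $\ell'=\ell>0$.
\end{proof}

\section{Homology of Arithmetic Quotients}\label{sec:homology}

\subsection{The metaplectic cover}\label{sec:cover}

By \cite{BD} (see \S3 there for tori, \S4 for simply connected groups, and
\S10 for adelic points), the form $B$ determines a topological central
extension
$$1\to\mu_m\to\wt G\to G(\A^\infty)\to1$$
with the following properties.
\begin{enumerate}
\item It splits over $G(F)$. (The adelic extension splits over $G(F)$, and it
is trivial at the infinite places because they are all complex.)
\item The preimages of the groups $G(F_v)$ commute with each other, and the
extension splits over some compact open subgroup.
\item Suppose that $G$ is split at $v$, with split maximal torus $T$. Over
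$T(F_v)$, the extension has a continuous section whose cocycle is
bimultiplicative and is given by
$$(\lambda(x),\mu(y))\mapsto(x,y)_v^{D(\lambda,\mu)}.$$
Here $D$ is an integral bilinear form on $X_*$ with
$D(\lambda,\mu)+D(\mu,\lambda)=B(\lambda,\mu)$.
\item It splits uniquely over the $F_v$-points of any unipotent subgroup.
These \emph{canonical} splittings are therefore compatible with conjugation.
\end{enumerate}
In particular, the commutator pairing on $T_p$ is~\eqref{eq:pairing}. The
section in (3) lifts $T_p^m$ to a central subgroup of the preimage $\wt T_p$ of
$T_p$.

\begin{lemma}\label{lem:symp}
The group $T_p/T_p^m$ is free of rank $2(l_0+rg)$ over $\Z/m\Z$, and the
pairing on it is perfect. The image of $\Delta$ is a free direct summand of
rank $rg$, isomorphic to $\Delta/\Delta^m$. If $p$ is odd, then the cocycle is
trivial on $\Delta$, the space $\Pi\otimes\F_p$ has dimension $2l_0+rg$, and
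the pairing on this space has rank $2l_0$.
\end{lemma}

\begin{proof}
For $v|p$ we have $F_v^\times\simeq\Z\times\mu(F_v)\times\Z_p^{[F_v:\Q_p]}$,
and $m$ divides the order of $\mu(F_v)$. This gives the first two ranks. The
pairing is perfect because both the Hilbert symbol and $B\bmod m$ are perfect.

Let $p$ be odd. If $\omega$ generates $\mu(F_v)$, then
$(\omega,\omega)_v=(\omega,-1)_v=1$, so the cocycle is trivial on $\Delta$. The
group $\Pi$ has finite index in $T_p/\Delta$. It is thus the product of
$\Z_p^{rd}\times\Z^{rg}$ and a finite group of order prime to $p$. Let
$\ol\Delta$ be the image of $\Delta$ in $T_p/T_p^m$. The pairing on $\Pi$ is
pulled back along a surjection onto $\ol\Delta^{\perp}/\ol\Delta$, where it is
perfect of rank $2l_0$.
\end{proof}

\subsection{Arithmetic quotients}

Fix a neat compact open subgroup $K^p=\prod_{v\nmid p}K_v$ together with a
splitting of $\wt G$ over it. Every sufficiently small $K^p$ has such a
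splitting.

Choose a split model of $G$ over $\OL_{F,p}$, with opposite Borel subgroups
$TN$ and $T\ol N$. Put $N_0=N(\OL_{F,p})$. Let $K(n)$ be the principal
congruence subgroup of level $p^n$, and let $T_n=T_p\cap K(n)$. For a subgroup
$\Theta\subset\Delta$ and large $n$, put
$$K_n(\Theta)=K^p\times\Theta\, K(n)N_0 .$$
Let $X_\infty$ be the symmetric space of $G(F\otimes\mathbf R)$. Give
$G(\A^\infty)$ and $\wt G$ the discrete topology, and define
$$\XX=G(F)\backslash(X_\infty\times G(\A^\infty)),\qquad
\wt\XX=G(F)\backslash(X_\infty\times\wt G).$$
By neatness, $K^p\times G(\OL_{F,p})$ acts freely on $\XX$. We set
$Y_n(\Theta)=\XX/K_n(\Theta)$. The tower in the introduction is
$Y_n=Y_n(\Delta)$.

Call $\Theta$ \emph{admissible} if the cocycle of \S\ref{sec:cover}(3) is
trivial on it. The subgroup $\Delta^m$ is always admissible, and $\Delta$ is
admissible if $p$ is odd.

\begin{lemma}\label{lem:split}
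Let $\Theta$ be admissible. For large $n$, there are compatible splittings $s$
of $\wt G$ over the groups $K_n(\Theta)$. They are canonical on $N_0$ and on
$\ol N\cap K(n)$, and they agree on $\Theta T_n$ with the section of
\S\ref{sec:cover}(3).
\end{lemma}

\begin{proof}
The cover splits over some $K(n_1)$. Any two splittings differ by an element of
the finite group $\Hom_{\mathrm{cont}}(K(n_1),\mu_m)$. So for large $n$ they
all have the same restriction $s$ to $K(n)$, and $s(K(n))$ is normalized by the
preimage of $G(\OL_{F,p})$. After increasing $n$, we may assume that
$T_n\subset T_p^m$, that $\Delta\cap K(n)=1$, and that $s$ agrees with the
given sections on $T_n$, $N\cap K(n)$ and $\ol N\cap K(n)$. The canonical lift
of $N_0$ normalizes $s(K(n))$, and the lift of $\Theta$ normalizes both. The
product of these three subgroups maps isomorphically onto
$\Theta K(n)N_0$.
\end{proof}

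\subsection{Hecke operators}\label{sec:hecke}

We consider three complexes of singular cochains.
\begin{itemize}
\item $\ol{\mathcal C}_n(\Theta)$ consists of the $K_n(\Theta)$-invariant
cochains on $\XX$ with values in $k$.
\item $\mathcal C_n(\Theta)$ consists of those with values in $W[1/p]/W$.
\item For admissible $\Theta$, $\wt{\mathcal C}_n(\Theta)$ consists of the
$s(K_n(\Theta))$-invariant cochains on $\wt\XX$ with values in $E/\OL$ on
which $\zeta\in\mu_m$ acts as the scalar $\zeta\in\OL$.
\end{itemize}
The first two are the cochain complexes of $Y_n(\Theta)$. Since the group
actions are free, the terms of the last two are divisible. Since
$\zeta\equiv1\bmod\varpi$, a cochain in the third complex which is killed by
$\varpi$ descends to $\XX$. Hence
\begin{equation}\label{eq:torsion}
\mathcal C_n(\Theta)[p]=\ol{\mathcal C}_n(\Theta)
=\wt{\mathcal C}_n(\Theta)[\varpi].
\end{equation}

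The usual Hecke operators act on the first two complexes. Write
$K=K_n(\Theta)$, and let $\wt t\in\wt G$ lift $t$. The operator
$$\sum_{u\in K/(K\cap tKt^{-1})}s(u)\,\wt t$$
is well defined on the third complex provided that
\begin{equation}\label{eq:compat}
\wt t^{-1}s(u)\wt t=s(t^{-1}ut)\qquad\text{for all }u\in K\cap tKt^{-1}.
\end{equation}
In that case, it induces the usual operator $[KtK]$ under~\eqref{eq:torsion}.
We need two instances of this.

\subsubsection{Operators at $p$}
Let $T^+\subset T_p$ be the monoid of $t$ with $tN_0t^{-1}\subset N_0$. Suppose
that $t\in T^+\cap\Theta^\perp$. By the Iwahori decomposition, it suffices to
check~\eqref{eq:compat} on the two unipotent factors and on $\Theta T_n$. On
the unipotent factors $s$ is canonical, and $\wt t$ commutes with the preimage
of $\Theta T_n$. So~\eqref{eq:compat} holds. The resulting operator is
$$U_{\wt t}=\sum_{u\in N_0/tN_0t^{-1}}s(u)\,\wt t .$$
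This formula is independent of $n$, and shows that
$U_{\wt t}\,U_{\wt t'}=U_{\wt t\wt t'}$.

\subsubsection{Operators away from $p$}
Let $\Sigma$ be the set of $v\nmid p$ at which $G$ is split and $K_v$ is
hyperspecial. For $v\in\Sigma$ and dominant $\lambda\in X_*$, put
$T_{v,\lambda}=[K_v\lambda(\pi_v)K_v]$, where $\pi_v$ is a uniformizer. Let
$\T$ be the tensor product of $k[T_p]$ and the spherical Hecke algebras over
$k$ at all $v\in\Sigma$.

\begin{lemma}\label{lem:lift}
For $v\in\Sigma$, the operator $T_{v,\lambda}^{\,m}$ on
$\ol{\mathcal C}_n(\Theta)$ is induced by an operator on
$\wt{\mathcal C}_n(\Theta)$. These operators are compatible as $n$ varies, and
commute with all the $U_{\wt t}$.
\end{lemma}

\begin{proof}
The order $q_v$ of the residue field is $1$ modulo $p$, because
$\mu_m\subset F_v$. By Macdonald's formula~\cite{Mac}, the Satake transform of
$T_{v,\lambda}$ is a power of $q_v$ times the Hall--Littlewood polynomial
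$P_\lambda$ with parameter $q_v^{-1}$. Modulo $p$, it is therefore the sum of
$e^\mu$ over the Weyl orbit of $\lambda$. Hence
$T_{v,\lambda}^{\,m}=T_{v,m\lambda}$ over $k$.

It remains to check~\eqref{eq:compat} for $t=\lambda(\pi_v)^m$. The group
$K_v\cap tK_vt^{-1}$ is generated by $T(F_v)\cap K_v$ and its intersections
with the root groups. Those intersections have pro-order prime to $p$, so any
splitting over them is the canonical one. Finally, $\wt t$ commutes with the
preimage of $T(F_v)$, because $t$ is an $m$-th power.
\end{proof}

\subsection{Existence of complexes}\label{sec:complexes}

Fix a strictly dominant element $z\in T_p^m$. For each of the three kinds of
cochain complex, take the direct limit over $n$, invert $U_z$, and take the
Pontryagin dual. Every element of $T_p$ is an element of $T^+$ times a power of
$z^{-1}$. So $T_p$ acts on the first two resulting chain complexes, and the
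preimage of $\Theta^\perp$ in $\wt T_p$ acts on the third. We let operators act
on duals by transposition. This changes the sign of the commutator pairing,
which has no effect on our arguments.

The following lemma is due to Hida~\cite{Hi95}; see also~\cite[\S6]{KT}.

\begin{lemma}\label{lem:fg}
The total homology of the complex so obtained from the
$\ol{\mathcal C}_n(\Theta)$ is finitely generated over $\Lambda$.
\end{lemma}

\begin{proof}
Fix a large $n_0$. The group $T_{n_0}/T_n$ acts freely on $Y_n(\Theta)$, so
the terms of the complex are compact projective $k[[T_{n_0}]]$-modules. Its
coinvariants compute the inverse limit of the ordinary homology groups of level
$T_{n_0}K_n(\Theta)$. These groups are independent of $n\ge n_0$, because on
cochains $U_z$ carries level $T_{n_0}K_{n+1}(\Theta)$ into level
$T_{n_0}K_n(\Theta)$. So the coinvariants have finite dimensional total
homology, and the lemma follows from Nakayama's lemma.
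\end{proof}

In particular, only finitely many maximal ideals of $\T$ occur in this homology
when $\Theta=\Delta$. We call them \emph{ordinary}. Fix one of them, $\m$, and
choose $h_0\in\T\smallsetminus\m$ lying in all the others. The element
$h=h_0^m$ is a polynomial in elements of $T_p^m$ and the operators
$T_{v,\lambda}^{\,m}$. By Lemma~\ref{lem:lift}, it lifts to an operator on each
of the three direct limits (with $U_z$ inverted) which commutes with the action
of the torus.

We now repeat the construction, inverting this operator as well before taking
duals. Call the resulting chain complexes $\ol C(\Theta)$, $C(\Theta)$ and
$\wt C(\Theta)$. Inverting an endomorphism of a module of finite length
extracts the summand on which it is invertible. Thus
$$H_i(\ol C(\Delta))=\ol M_i,\qquad H_i(C(\Delta))=M_i .$$

\begin{prop}\label{prop:complexes}
Let $\Theta$ be admissible.
\begin{enumerate}
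\item The terms of $C(\Theta)$ and $\wt C(\Theta)$ are $p$-torsion free, and
$$C(\Theta)/p=\ol C(\Theta)=\wt C(\Theta)/\varpi,$$
compatibly with the action of $\Theta^\perp$.
\item The total homology of $C(\Theta)$ is finitely generated over
$W[[\Gamma^m]]$, and that of $\wt C(\Theta)$ is finitely generated over
$\OL[[\Gamma^m]]$.
\item As a complex of $\Lambda$-modules, $\ol C(\Delta^m)$ has a filtration
with $m^{rg}$ graded pieces, each isomorphic to $\ol C(\Delta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Divisibility and~\eqref{eq:torsion} are preserved by direct limits, and (1) is
their dual. Part (2) follows from (1), Lemma~\ref{lem:fg} and Nakayama's lemma
for compact modules.

For (3), the group $\Delta/\Delta^m$ acts freely on $Y_n(\Delta^m)$ with
quotient $Y_n$. So the terms of $\ol C(\Delta^m)$ are flat over
$k[\Delta/\Delta^m]$, and its coinvariants are $\ol C(\Delta)$. Since
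$\Delta/\Delta^m$ is a $p$-group of order $m^{rg}$, its group algebra has a
composition series with $m^{rg}$ factors, all trivial. Tensoring this series
with $\ol C(\Delta^m)$ gives the filtration.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:div}}

Take $\Theta=\Delta^m$, so that $\Theta^\perp=T_p$ and all of $\wt T_p$ acts on
$\wt C(\Theta)$. Let $\p_0$ be the preimage of $\p$ in $\OL[[\Gamma^m]]$, and
let $S$ be the localization of $\OL[[\Gamma^m]]$ at $\p_0$. We compute
$$\chi=\sum_i(-1)^i\length_S H_i(\ol C(\Theta))_{\p_0}$$
in two ways.

Since $k$ is perfect, $k[[\Gamma^m]]$ is the ring of $m$-th powers in
$\Lambda$. So $\p$ is the only prime of $\Lambda$ over $\p_0$, and the residue
field of $\p_0$ is the field of $m$-th powers in that of $\p$. Now $\Lambda/\p$
is a complete local domain of dimension $l_0-s$ with finite residue field.
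This field extension therefore has degree $m^{l_0-s}$. By
Proposition~\ref{prop:complexes}(3), the lengths in $\chi$ are finite, and
\begin{equation}\label{eq:chi}
\chi=m^{rg}\cdot m^{l_0-s}\cdot e(\p).
\end{equation}

On the other hand, put $\wt H_i=H_i(\wt C(\Theta))_{\p_0}$. By
Proposition~\ref{prop:complexes}, these are finitely generated $S$-modules,
and they sit in exact sequences of the form~\eqref{eq:ses}. Hence
$$\chi=\sum_i(-1)^i
\bigl(\length(\wt H_i/\varpi)-\length(\wt H_i[\varpi])\bigr).$$
By Lemma~\ref{lem:symp}, $T_p/T_p^m$ has a symplectic basis consisting of
$l_0+rg$ pairs. Lift it to $\wt T_p$. The lifts act $S$-linearly on $\wt H_i$,
because $\Gamma^m$ is central. Lemma~\ref{lem:div} shows that $m^{l_0+rg}$
divides $\chi$. Comparing with~\eqref{eq:chi}, we find that $m^s$ divides
$e(\p)$. \qed

\subsection{Proof of Theorem~\ref{thm:coiso} and Corollary~\ref{cor:recip}}

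Now $p$ is odd, and we take $\Theta=\Delta$. Let $\wt\Pi$ be the quotient of
the preimage of $\Delta^\perp$ by its central subgroup $s(\Delta)$. This is a
central extension of $\Pi$ by $\mu_m$. Form its group algebra over $\OL$,
completed along the maximal compact subgroup as in the definition of $R$, and
identify $\zeta\in\mu_m$ with $\zeta\in\OL$. The resulting ring $\wt R$ acts on
$\wt C(\Delta)$. It is $\OL$-flat, and $\wt R/\varpi=R$. For $t,t'\in\Pi$ we
have
$$\wt t\,\wt t'-\wt t'\,\wt t=(\zeta^{\langle t,t'\rangle}-1)\,\wt t'\,\wt t
\equiv\varpi\,\langle t,t'\rangle\,\wt t'\,\wt t \mod\varpi^2 .$$
So $\wt R$ induces the bracket on $R$ defined in the introduction.

The image of $T_p^m$ generates a central Noetherian subalgebra $\wt R_0$ (after
the same completion), and $\wt R$ is finite over it. The image of $\wt R_0$ in
$R$ contains all $m$-th powers. Hence $\PP$ is the only prime of $R$ over its
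preimage $\PP_0$ in $\wt R_0$. The ring $R$ is regular, being a finite product
of Laurent polynomial rings over power series rings over finite fields. It
follows that $\wt R_{\PP_0}$ is a quantization of $R_\PP$. By
Proposition~\ref{prop:complexes}, we may apply Proposition~\ref{prop:coiso}
with
$$\wt C=\wt C(\Delta)_{\PP_0},\qquad A_W=(R_W)_\PP,\qquad C=C(\Delta)_\PP .$$
Its hypotheses (a) and (b) are those of the theorem. We conclude that
$\{\PP,\PP\}\subset\PP$.

Let $\kappa$ be the residue field of $\PP$, and let $\n=\PP R_\PP$. The map
$t\mapsto dt/t$ identifies $\Pi\otimes\kappa$ with
$\Omega_{R/\F_p}\otimes_R\kappa$. Since $\kappa$ is separable over $\F_p$,
there is an exact sequence
$$0\to\n/\n^2\to\Pi\otimes\kappa\to\Omega_{\kappa/\F_p}\to0 .$$
The prime $\PP$ lies in the support of a module which is finitely generated
over $k[[\Gamma^m]]$. So $R/\PP$ is a complete local domain with finite residue
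field, and $\dim_\kappa\Omega_{\kappa/\F_p}=\dim R/\PP$.

The bracket is a derivation in each variable. The inclusion
$\{\PP,\PP\}\subset\PP$ therefore says that $\n/\n^2$ is isotropic in
$\Pi\otimes\kappa$. By Lemma~\ref{lem:symp}, this space has dimension
$2l_0+rg$ and its pairing has rank $2l_0$. An isotropic subspace thus has
codimension at least $l_0$. Hence $\dim R/\PP\ge l_0$, which proves
Theorem~\ref{thm:coiso}.

If equality holds, then $\n/\n^2$ is a maximal isotropic subspace. It contains
the radical, and its image in $V\otimes\kappa$ is Lagrangian. Its annihilator
is therefore a Lagrangian subspace of $\Hom(V,\kappa)$. By the exact sequence,
this annihilator is the set of homomorphisms $t\mapsto\xi(t)/t$, where $\xi$
runs over the derivations of $\kappa$. This proves
Corollary~\ref{cor:recip}. \qed

\begin{remark}\label{rem:sharp}
The existence of the two lifts does not by itself imply~\eqref{eq:main}.
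Consider the module $k[x]/(x-1)^m$ over $k[x^{\pm1},y^{\pm1}]$, with $y$ acting
trivially. It has the commutative lift $W[x]/(x^m-1)$. It also has the lift
$\OL[x]/(x^m-1)$, on which $y$ acts by $x^i\mapsto\zeta^ix^i$, so that
$yx=\zeta xy$. Its support is a point in a symplectic plane, and its
multiplicity is exactly $m$. To exclude such components from the cohomology of
an arithmetic group would require a further idea.
\end{remark}

\begin{thebibliography}{ACC+}

\bibitem[ACC+]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm,
B.~Le~Hung, J.~Newton, P.~Scholze, R.~Taylor and J.~Thorne,
\emph{Potential automorphy over CM fields}, Ann. of Math. \textbf{197} (2023).

\bibitem[Bit]{Bit} T.~Bitoun, \emph{On the $p$-supports of a holonomic
$\mathcal D$-module}, Invent. Math. \textbf{215} (2019).

\bibitem[BD]{BD} J.-L.~Brylinski and P.~Deligne, \emph{Central extensions of
reductive groups by $\mathbf K_2$}, Publ. Math. IH\'ES \textbf{94} (2001).

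\bibitem[CG]{CG} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond
the Taylor--Wiles method}, Invent. Math. \textbf{211} (2018).

\bibitem[Ful]{Ful} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer,
1998.

\bibitem[Gab]{Gab} O.~Gabber, \emph{The integrability of the characteristic
variety}, Amer. J. Math. \textbf{103} (1981).

\bibitem[Gin]{Gin} V.~Ginzburg, \emph{Lectures on $\mathcal D$-modules},
University of Chicago notes, 1998.

\bibitem[Han]{Han} D.~Hansen, \emph{Universal eigenvarieties, trianguline
Galois representations, and $p$-adic Langlands functoriality}, with an appendix
by J.~Newton, J. Reine Angew. Math. \textbf{730} (2017).

\bibitem[Hi95]{Hi95} H.~Hida, \emph{Control theorems of $p$-nearly ordinary
cohomology groups for $\SL(n)$}, Bull. Soc. Math. France \textbf{123} (1995).

\bibitem[Hi98]{Hi98} H.~Hida, \emph{Automorphic induction and Leopoldt type
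conjectures for $\GL(n)$}, Asian J. Math. \textbf{2} (1998).

\bibitem[HL]{HL} R.~Hill and D.~Loeffler, \emph{$p$-adic interpolation of
metaplectic forms of cohomological type}, arXiv:1110.0309.

\bibitem[KT]{KT} C.~Khare and J.~Thorne, \emph{Potential automorphy and the
Leopoldt conjecture}, Amer. J. Math. \textbf{139} (2017).

\bibitem[Mac]{Mac} I.~G.~Macdonald, \emph{Spherical functions on a group of
$p$-adic type}, Publ. Ramanujan Institute 2, Madras, 1971.

\bibitem[Sch]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally
symmetric varieties}, Ann. of Math. \textbf{182} (2015).

\end{thebibliography}

\end{document}
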